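\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\title{\textbf{Entire translating surfaces for all powers of the mean curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the entire graphs in $\R^3$ that translate under the flow by a power $\alpha\le\frac12$ of the mean curvature, with no assumption of convexity, growth or symmetry. For $\frac18\le\alpha\le\frac12$ they are the cylinders and a single one-parameter family, indexed by the smaller principal curvature at the tip. For $\alpha\le\frac13$ every solution other than a cylinder blows down to a unique shrinking curve, and the solutions with a given blow-down are parametrized by the unstable eigenspace of that curve. We also find the exact number of derivatives at the tip that determine a solution. For $\alpha>\frac12$ the same arguments remove the Hessian growth condition from S.~Chen's symmetry theorem.
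\end{abstract}

\section{\textbf{Introduction}}
Translating solutions are the models for slowly forming singularities of curvature flows. For the mean curvature flow in $\R^3$ the translating graphs are completely known. Wang \cite{Wang} showed that the rotationally symmetric bowl is the only entire convex one. Spruck and Xiao \cite{SX} showed that convexity is automatic, and Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} classified the graphs over strips.

This paper concerns the flow with speed $H^\alpha$, $\alpha>0$. Throughout we write $p=1/\alpha$ and $W=\sqrt{1+|Du|^2}$. The graph of a function $u$ of two variables translates vertically with unit speed if
\begin{equation}\label{eq}
Lu:=W^p\,\mathrm{div}\frac{Du}{W}=a^{ij}(Du)u_{ij}=1,\qquad a^{ij}=W^{p-1}\Big(\delta_{ij}-\frac{u_iu_j}{W^2}\Big).
\end{equation}
For every $\alpha$ there is an entire convex radial solution, the bowl (see \cite{Re}). Put $u_h(x)=h^{-1}u(h^{\frac1{1+\alpha}}x)$. For $\alpha>\frac12$, Chen \cite[Theorem 1]{Chen} proved that every entire convex solution satisfies
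\begin{equation}\label{round}
u_h\to\frac{|x|^{1+\alpha}}{1+\alpha}\quad\text{locally uniformly as } h\to\infty .
\end{equation}
He deduced that $u$ is a bowl if $D^2u$ obeys a growth condition. (His equation contains a parameter, which can be scaled to $1$ when it is positive.) Torres Santaella \cite{TS} recently proved, for general speeds, that the bowl is unique among convex translators asymptotic to it.

As Chen pointed out, these conclusions fail for $\alpha\le\frac12$. Let $U_0$ be the even solution of $U_0''=(1+U_0'^2)^{\frac{3-p}2}$ with $U_0(0)=0$. Then
\begin{equation}\label{cyl}
tx_1+U_t(x_2),\qquad U_t(y)=(1+t^2)^{\frac{p+1}2}U_0\big((1+t^2)^{-\frac p2}y\big),
\end{equation}
solves \eqref{eq}, and it is entire exactly when $\alpha\le\frac12$. We call these solutions, with their rotations and translations, \emph{cylinders}. We know of no earlier classification in this range, and to give one is our main purpose.

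The answer involves the shrinking solutions of the flow of curves by $\kappa^\alpha$. A \emph{shrinker} is a closed convex curve $\Gamma$ whose support function $S_*>0$ satisfies $S_*''+S_*=S_*^{-p}$. Let $u_\Gamma$ be the function that is homogeneous of degree $1+\alpha$ and equals $\frac1{1+\alpha}$ on $\Gamma$. The operator
$$\cJ\varphi=\alpha S_*^{p+1}(\varphi''+\varphi)+\varphi$$
is self-adjoint in $L^2(S_*^{-p-1}d\theta)$, and its largest eigenvalue is $1+\alpha$. Let $E_\Gamma$ be the span of its eigenfunctions with positive eigenvalue. Let $n_\alpha$ be the largest integer with $n_\alpha^2<1+p$. By Andrews \cite{An2}, the shrinkers are the following.
\begin{itemize}
\item The unit circle. The eigenvalues are $1-\alpha(k^2-1)$, so $\dim E_\Gamma=2n_\alpha+1$.
\item For $\alpha=\frac13$, the centred ellipses of area $\pi$. Along this two-parameter family $\dim\ker\cJ=2$, so $\dim E_\Gamma=3$ as for the circle.
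\item For each integer $3\le n\le n_\alpha$, one curve up to rotation whose support function has least period $2\pi/n$. These occur only for $\alpha<\frac18$. Here $\ker\cJ=\R S_*'$ and $\dim E_\Gamma=2n-1$, see Choi and Sun \cite{CS1}.
\end{itemize}
When $\alpha>1$ we assume that solutions are convex. No such assumption is made when $\alpha\le1$. We call an entire solution \emph{normalized} if $D^2u>0$ and $\min u=u(0)=0$.

\begin{theorem}
Let $\alpha>0$ and let $u$ be an entire solution of \eqref{eq}.

\emph{(i)} Either $u$ is a cylinder, or it is normalized after a translation of $\R^3$.

\emph{(ii)} Let $u$ be normalized and let $h\to\infty$. Either $u_h\to u_\Gamma$ locally uniformly for some shrinker $\Gamma$, or else $\frac13<\alpha\le\frac12$ and $u_h$ tends to $0$ on a line and to $+\infty$ off that line.
\end{theorem}

\begin{theorem}
\emph{(i)} Let $\frac18\le\alpha\le\frac12$. For each $\mu\in(0,\frac12]$ there is exactly one normalized solution $u^\mu$ with $D^2u^\mu(0)=\mathrm{diag}(\mu,1-\mu)$. Up to translations and rotations about the vertical axis, the entire solutions are the $u^\mu$ and the cylinders.

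\emph{(ii)} Let $0<\alpha\le\frac13$ and let $\Gamma$ be any shrinker. The entire solutions with $u_h\to u_\Gamma$ correspond bijectively to the elements $y\in E_\Gamma$. The solution belonging to $y$ is characterized by $u-\bar u_y\to0$ at infinity, where $\bar u_y$ is given by the finite expansion \eqref{formal}.

\emph{(iii)} If $\alpha>\frac12$, every entire solution is a translate of the bowl.
\end{theorem}

Together the two theorems list the entire solutions for every $\alpha>0$.

\begin{corollary}
Let $m=\max\{2,n_\alpha\}$. A normalized solution is determined by its Taylor polynomial of degree $m$ at the origin, and for $\alpha\le\frac12$ this degree cannot be lowered. Moreover, \eqref{round} holds for all normalized solutions if and only if $\alpha\in[\frac18,\frac13)\cup(\frac12,\infty)$.
\end{corollary}

\emph{Remark 1.} For $\alpha\le\frac12$ every complete translating graph is entire (Remark 2), so all complete graphs are classified in that range. Chen's theorem \eqref{round} is used only for $\alpha>\frac12$.

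The closest earlier results concern other equations. Convex ancient solutions of the flow of curves by $\kappa^\alpha$ were studied in \cite{BC} for $\frac12<\alpha\le1$. Choi and Sun \cite{CS2} classified the closed ones for $\alpha\le\frac13$, and found that no slow modes occur at the critical powers $\alpha=\frac1{k^2-1}$. B.~Choi, K.~Choi and Kim \cite{CCK1,CCK2} classified the surfaces translating by small powers of the Gauss curvature. Theorem 2(ii) is the counterpart of their result, and we follow them in studying the support functions of the level curves through the spectrum of $\cJ$. Counting nodal lines of a difference of translators is a method used in \cite{HIMW}, and constructing solutions through the Legendre transform is taken from \cite{Wang}. Much of our work goes into solutions whose level curves are unbounded or become thin, which are treated in Lemmas 2, 4 and 5.

Sections 2 and 3 prove the two parts of Theorem 1. Section 4 proves Theorem 2, and Section 5 proves Corollary 1.

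\section{\textbf{Proof of the first part of Theorem 1}}
The letters $c,C$ denote positive constants, and $f\approx g$ means $cg\le f\le Cg$. Solutions of \eqref{eq} are real analytic. A derivative of a solution, and a difference of two solutions, satisfy linear elliptic equations with no term of order zero. A convex solution satisfies $0\le D^2u\le a^{-1}\le W^{3-p}I$, and so
\begin{equation}\label{DW}
|DW|\le W\qquad\text{if } p\ge2 .
\end{equation}
By Schauder's estimates, for $p\ge2$ any sequence of convex solutions on discs exhausting $\R^2$, with $u(0)$ and $Du(0)$ bounded, has a subsequence converging smoothly to an entire solution.

Let $\Sigma$ be the graph of a solution. Denote its height function by $z$, its second fundamental form by $A$, and its Gauss curvature by $K=\kappa_1\kappa_2$. Put $\nu=1/W$, so that $H=\nu^p$. Then
\begin{equation}\label{nu}
\nabla^2z=\nu A,\qquad \nabla\nu=-A\nabla z,\qquad \nabla^2\nu=-\nabla_{\nabla z}A-\nu A^2 .
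\end{equation}
Let $b=p\nu^{p-1}\nabla z$ and $\cL=\Delta+b\cdot\nabla$. From \eqref{nu} and Simons' identity,
$$\cL\nu+|A|^2\nu=0,\qquad \cL A+|A|^2A=(1-\alpha)\frac{\nabla H\otimes\nabla H}H-(p-1)HA^2 .$$
Let $G=K/H$ and $B_{kij}=\nabla_kA_{ij}-H_kA_{ij}/H$. In a principal frame,
$$\cL G+|A|^2G=\frac{(1-\alpha)X-|B|^2}{H}-2(p-1)HG^2,\qquad X=\frac{\kappa_2^2H_1^2+\kappa_1^2H_2^2}{H^2}.$$
The tensor $B$ is symmetric and trace-free in $i,j$. The Codazzi equations give $B_{112}-B_{211}=\kappa_1H_2/H$ and $B_{212}-B_{122}=\kappa_2H_1/H$. Hence $|B|^2\ge X$. By \eqref{nu}, $X=p^2\nu^{2p-2}(1-\nu^2)G^2$. Therefore $Z=G/\nu$ satisfies
\begin{equation}\label{Z}
\cL Z+2\nabla\log\nu\cdot\nabla Z\le-\nu^{p-1}\big[p(1-\nu^2)+2(p-1)\nu^2\big]Z^2 .
\end{equation}

\begin{lemma}
Let $p>1$, and let $u$ be a solution of \eqref{eq} with complete graph. Then $D^2u\ge0$.
\end{lemma}

\emph{Proof.} First, $|A|$ is bounded. Otherwise we can choose points where $|A|=\Lambda_j\to\infty$ and such that $|A|\le2\Lambda_j$ within intrinsic distance $j/\Lambda_j$. After dilation by $\Lambda_j$, the mean curvature tends to zero in $C^1$. By Schauder's estimates a subsequence converges in $C^2$ to a complete nonflat minimal surface whose normals lie in a closed hemisphere. No such surface exists \cite{Os}. So the equation for $\nu$ has bounded coefficients, and Harnack's inequality and interior estimates give $|\nabla\nu|\le C\nu$.

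Next we improve this to $|\nabla\nu|\le C\nu^p$. For $\eps>0$ the number
$$m_\eps=\sup_\Sigma\frac{|\nabla\nu|}{\nu(\nu+\eps)^{p-1}}$$
is finite. Suppose $m_\eps\to\infty$ as $\eps\to0$. Choose a point where the quotient exceeds $(1-\eps)m_\eps$, and let $\nu_\eps$ be the value of $\nu$ there. Then $\nu_\eps\to0$. Dilate by $m_\eps(\nu_\eps+\eps)^{p-1}$, and put $f=\nu/\nu_\eps$ and $\vartheta=\nu_\eps/(\nu_\eps+\eps)$. On the dilated surface
$$|\nabla f|\le f(\vartheta f+1-\vartheta)^{p-1},$$
while $f=1$ and $|\nabla f|\ge1-\eps$ at the base point. So $\frac12\le f\le2$ on a ball of fixed radius. By \eqref{nu},
\begin{equation}\label{Anu}
|A|\le C(|\nabla\nu|+H)\qquad\text{where }\nu\le\tfrac12 .
\end{equation}
Thus the dilated $A$ and $b$ tend to zero on this ball. By $W^{2,q}$ estimates, along a subsequence $\vartheta$ converges and $f$ converges in $C^1$ to a harmonic function on a flat disc. For the limit, the function
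$$\log|\nabla f|-\log f-(p-1)\log(\vartheta f+1-\vartheta)$$
has a maximum at the centre. But its Laplacian there is at least $|\nabla f|^2/f^2=1$, a contradiction.

It follows from \eqref{Anu} that $|A|\le CH$ on $\Sigma$, and so $|Z|\le C\nu^{p-1}$. Suppose $\inf Z<0$. The Omori--Yau principle \cite{Yau} gives points along which $Z\to\inf Z$, $\nabla Z\to0$ and $\liminf\Delta Z\ge0$. At these points $\nu\ge c$, and \eqref{Z} is violated. Hence $K\ge0$, and the lemma follows since $H>0$. \qed

\medskip
\emph{Remark 2.} If $p\ge2$, then Lemma 1 and \eqref{DW} bound $Du$ on every disc contained in the domain. By completeness the domain is $\R^2$.

\begin{lemma}
Let $u$ be an entire solution with $D^2u>0$. If $p=2$, then $0\in Du(\R^2)$. If $p>2$, then $Du(\R^2)=\R^2$.
\end{lemma}

\emph{Proof.} Assume $u(0)=0$. The set $O=Du(\R^2)$ is open and convex. Suppose $O\ne\R^2$. After a rotation, $\lambda=\sup u_1$ is finite and $\partial O$ meets the line $\{\lambda\}\times\R$. Translate the graph along points whose gradients tend to such a boundary point. In the limit $u_1$ attains its maximum, so it is constant. The limit is thus a cylinder, with gradient image $\{\lambda\}\times\R$. This line lies in $\overline O$, and hence $O=(\lambda_-,\lambda)\times\R$ with $\lambda_-\ge-\infty$. In particular $u-\lambda x_1$ decreases in $x_1$, and
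\begin{equation}\label{low}
u\ge tx_1-C_t\qquad\text{for all } t\in(\lambda_-,\lambda).
\end{equation}
Let $Y$ be the inverse of $U_\lambda$ on $[0,\infty)$.

\emph{Claim.} Fix $\eps\in(0,1)$ and $M>0$. Let $D$ be large and $0\le D'\le D$. Suppose that $P,P'\in\{x_1\le MD\}$ satisfy $u(P)\le\lambda P_1+D$ and $u(P')\le\lambda P_1'+D'$. Then
$$|P_2-P_2'|\le(1+\eps)\big(Y(D+\eps D)+Y(D'+\eps D)\big).$$

Suppose not, with $P_2>P_2'$ say. There is $y_0\in(P_2',P_2)$ such that $\bar U(y)=(1+\eps)U_\lambda(\frac{y-y_0}{1+\eps})$ exceeds $D+\eps D$ at $P_2$ and exceeds $D'+\eps D$ at $P_2'$. Let $T=M'D$ with $M'\ge M$, and put
$$\bar u=\lambda x_1+\bar U(x_2)+2D\,T^{-2}(x_1-2T)^2-\eps D/2\quad\text{on }[T,3T]\times[P_2',P_2].$$
On this rectangle $u-\lambda x_1\le D$, and on its lower side $u-\lambda x_1\le D'$. So $u<\bar u$ on the boundary. By \eqref{low}, $u>\bar u$ at $(2T,y_0)$ once $D$ is large, depending on $M'$. At a positive interior maximum of $u-\bar u$ we have $L\bar u\ge1$, $\bar U\le2D$ and $|\bar u_1-\lambda|\le4/M'$. The first integral $(1+U_0'^2)^{\frac{p-1}2}=1+(p-1)U_0$ gives $a^{11}(D\bar u)\le CD$ there. Also
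$$a^{22}(t,\eta)=(1+t^2)(1+t^2+\eta^2)^{\frac{p-3}2}$$
has bounded logarithmic derivative in $t$. Hence
$$L\bar u\le\frac C{M'^2}+\frac{1+C/M'}{1+\eps}<1$$
if $M'$ was chosen large. This proves the Claim.

\emph{The case $p=2$.} Suppose $0\notin O$. After a rotation by $\pi$ if necessary, $\lambda\le0$. Fix $t\in(\lambda_-,\lambda)$, so that $t^2>\lambda^2$. The set $K_h=\{u\le tx_1+h\}$ lies in a disc $B_{Ch}$. Here $U_0=\cosh-1$, so by the Claim $K_h$ lies in a strip $|x_2-y_h|\le(1+2\eps)(1+\lambda^2)\log h$ for large $h$. If $\eps$ is small, $U_t(x_2-y_h)=o(h)$ on this strip. Then $u-tx_1-U_t(x_2-y_h)$ is positive on $\partial K_h$ and nonpositive at the origin. This contradicts the maximum principle.

\emph{The case $p>2$.} Let $\phi(t,\eta)$ be the Legendre transform of $u$. For $2\times2$ matrices, $\det(M-a)=(1-\mathrm{tr}(aM^{-1}))\det M+\det a$. So \eqref{eq} becomes
\begin{equation}\label{MA}
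D^2\phi>a(\xi),\qquad\det(D^2\phi-a(\xi))=\det a(\xi)=(1+|\xi|^2)^{p-2},
\end{equation}
where $\xi=(t,\eta)$. The function $u^R=R^{1-p}u(R^{p-1}x_1,R^{p-2}x_2)$ has Legendre transform $\phi^R=R^{1-p}\phi(t,R\eta)$. The transform $U_t^*$ of $U_t$ satisfies $(U_t^*)''=a^{22}(t,\cdot)$. Hence, as $R\to\infty$,
$$\psi^R(t,\eta):=R^{1-p}U_t^*(R\eta)\to\psi(t,\eta):=\frac{(1+t^2)|\eta|^{p-1}}{(p-1)(p-2)} .$$
By \eqref{MA}, the difference $\zeta^R=\phi^R-\psi^R$ is convex in $\eta$, and
\begin{equation}\label{prod}
\zeta^R_{\eta\eta}\,\phi^R_{tt}\ge|\eta|^{2p-4}\quad\text{in } O .
\end{equation}

Along a sequence $R\to\infty$, the epigraphs of $u^R$ converge to that of a convex function $u^\infty$ with values in $(-\infty,\infty]$. By \eqref{low}, $u^\infty(0)=0$ and $u^\infty\ge tx_1$ for $t\in(\lambda_-,\lambda]$. The Claim with $P'=0$ and $D'=0$ shows that $u^\infty\ge\lambda x_1+\psi(\lambda,\cdot)^*(x_2)$. So the transform $\phi^\infty$ of $u^\infty$ satisfies $\phi^\infty(t,0)\le0$ for these $t$, and $\phi^\infty(\lambda,\cdot)\le\psi(\lambda,\cdot)$. By convexity it is finite in $O$. The Legendre transform preserves convergence of epigraphs, and so $\phi^R\to\phi^\infty$ locally uniformly in $O$ \cite[Theorems 11.34 and 7.17]{RW}.

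Both $\zeta^R(t,0)$ and $\zeta^R_\eta(t,0)=R^{2-p}\phi_\eta(t,0)$ tend to zero. Hence $\phi^\infty\ge\psi$ in $O$. Convexity in $t$ now shows, for $|\eta|\le3$ and $t$ near $\lambda$, that $\phi^\infty$ is uniformly Lipschitz in $t$ and that
$$0\le\phi^\infty-\psi\le C(\lambda-t).$$
Let $Q_j=[\lambda-2^{1-j},\lambda-2^{-j}]\times[1,2]$ with $j$ large. By convexity in $\eta$ we have $\limsup_R\iint_{Q_j}\zeta^R_{\eta\eta}\le C4^{-j}$. By \eqref{prod} and the Cauchy--Schwarz inequality, $\liminf_R\iint_{Q_j}\phi^R_{tt}\ge c$, with $c$ independent of $j$. Summing over sufficiently many $j$ contradicts the Lipschitz bound. \qed

\medskip
\emph{Proof of the first part of Theorem 1.} The solution is convex, by Lemma 1 if $\alpha<1$ and by \cite[Theorem 1.1]{SX} if $\alpha=1$. By \eqref{Z} and the strong maximum principle, either $K\equiv0$ or $K>0$. A complete flat surface in $\R^3$ is ruled by parallel lines \cite{HN}, so in the first case $u$ is a cylinder. In the second case $u$ has a minimum, by Lemma 2 if $p\ge2$ and by \eqref{round} if $p<2$. \qed

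\section{\textbf{Proof of the second part of Theorem 1}}
Let $u$ be normalized. Put $\Omega_h=\{u<h\}$ and $\ell=((1+\alpha)h)^{\frac1{1+\alpha}}$. Let $s(\theta,h)$ be the support function of $\Omega_h$, and set
$$v=s_h,\qquad r=s_{\theta\theta}+s,\qquad q=v_\theta^2-rv_h,\qquad F(v)=v^p(1+v^2)^{\frac{3-p}2}.$$
Let $n$ and $T$ be the unit normal and tangent of $\partial\Omega_h$. Differentiating the identity $Du(sn+s_\theta T)=n/v$ gives $u_{TT}=\frac1{rv}$, $u_{nT}=-\frac{v_\theta}{rv^2}$ and $u_{nn}=\frac q{rv^3}$. So $D^2u>0$ means $r>0>v_h$, and
\begin{equation}\label{supp}
Lu=W^{p-1}u_{TT}+W^{p-3}u_{nn}=\frac{1+v^2+q}{rF(v)} .
\end{equation}
In particular $q>0$ and $v\le s/h$.

Denote the width, diameter and area of $\Omega_h$ by $\omega$, $d$ and $\cA$, and let $\rho=\min_\theta s$. Then $\cA\approx\omega d\ge\rho d$. For $p\ge1$, \eqref{supp} gives $r\ge v^{-p}\ge h^ps^{-p}$. We have $\int r\,d\theta\le\pi d$, and $s\le2\rho$ on an interval of length $\rho/d$. It follows that
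\begin{equation}\label{rho}
\rho^{p-1}d^2\ge ch^p=c'\ell^{p+1}.
\end{equation}
We call $u$ \emph{collapsed} if $\liminf_{h\to\infty}\omega/\ell=0$.

\begin{lemma}
Let $p\ge2$ and consider a sequence of heights $h\to\infty$.

\emph{(a)} If $\omega/\ell\to0$, a subsequence of $\Omega_h/\ell$ converges to a full line through the origin.

\emph{(b)} If $\omega\ge\delta\ell$, then $s\approx\ell$, with constants depending on $\delta$.
\end{lemma}

\emph{Proof.} (a) Choose coordinates with $\Omega_h\subset\{|x_2|\le\omega\}$, and let $t=\pm\eps\ell^\alpha$. By \eqref{cyl}, $U_t(x_2)=o(h)$ on $\Omega_h$. The function $u-tx_1-U_t(x_2)$ vanishes at the origin, so it is nonpositive somewhere on $\partial\Omega_h$. At that point $\pm x_1\ge c\ell/\eps$. Since $\eps$ is arbitrary, (a) follows.

(b) Suppose $\Omega_h$ contains an ellipse with semi-axes $l_1\ge l_2$. In coordinates adapted to it, let $\bar u=2h(x_1^2/l_1^2+x_2^2/l_2^2)$. Then $u-\bar u$ has an interior maximum in the ellipse, and there
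\begin{equation}\label{ell}
1\le L\bar u=4hW^{p-3}\Big(\frac{1+\bar u_2^2}{l_1^2}+\frac{1+\bar u_1^2}{l_2^2}\Big).
\end{equation}
Take $l_1=M\ell$ and $l_2=\delta\ell/4$. Since $W^{p-3}(1+\bar u_1^2)\le W^{p-2}(1+|\bar u_1|)$, the right side is at most $C_\delta(M^{-1}+\ell^{-\alpha})$. So $M$ is bounded, and John's theorem gives $d\le C\ell$. Then \eqref{rho} gives $\rho\ge c\ell$. \qed

\medskip
\emph{Remark 3.} We shall use the following classical argument of Rad\'o. Let $f$ be a nonconstant difference of two solutions, and let $x_0$ be a critical point of $f$ in a bounded convex domain $\Omega$. The Taylor series of $f-f(x_0)$ begins with a polynomial of degree $k\ge2$, which is harmonic after a linear change of variables. So $x_0$ is an isolated zero of $Df$, of index $1-k$, and it is surrounded by $2k$ sectors on which $f-f(x_0)$ alternates in sign. By the maximum principle, each sector can be joined to $\partial\Omega$ by a path on which this sign is kept. Two paths of the same sign cannot meet, since they would enclose a sector of the other sign. Hence $f-f(x_0)$ changes sign at least $2k$ times on $\partial\Omega$.

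\begin{lemma}
Let $p\ge2$. Let $u$ and $\tilde u$ be normalized solutions with $D^2u(0)=D^2\tilde u(0)$. If $u$ is collapsed, then $u=\tilde u$. In particular, a collapsed solution is even in each of its principal coordinates at the origin.
\end{lemma}

\emph{Proof.} Suppose $u\ne\tilde u$. By Remark 3, $D(u-\tilde u)$ has degree at most $-2$ on a small disc $B$ about the origin, and we may assume $|u-\tilde u|<1$ on $\overline B$. Both properties persist when $\tilde u$ is rotated slightly.

Choose $h_j\to\infty$ such that $K_j=\Omega_{h_j}/\ell_j$ converges to a line $\Lambda$. In any fixed disc about the origin, $\partial K_j$ consists of two arcs, and by convexity they converge to $\Lambda$ in $C^1$. For $|t|\le1$ let $\tilde K_j(t)=\{\tilde u<h_j-t\}/\ell_j$. These sets lie between $\frac12\tilde K_j(0)$ and $2\tilde K_j(0)$. By Lemma 3, after passing to a subsequence, one of the following holds uniformly in $t$.

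First, $\tilde K_j(t)$ may converge to a line. We then rotate $\tilde u$ slightly, if necessary, so that this line differs from $\Lambda$. Each arc of $\partial K_j$ meets each arc of $\partial\tilde K_j(t)$ at most once, and transversally.

Second, we may have $B_c\subset\tilde K_j(t)\subset B_C$. The outer normal of $\tilde K_j(t)$ then satisfies $n\cdot x\ge c$. So a point moving away from the origin along any of the four half-arcs of $\partial K_j$ can cross $\partial\tilde K_j(t)$ only outwards, and transversally.

Fix a large $j$, and put $f=u-\tilde u$ and $\Omega=\Omega_{h_j}$. In both cases $f|_{\partial\Omega}$ takes each value in $[-1,1]$ at most four times, always with nonzero derivative. By Remark 3, every critical point of $f$ in $B$ has index $-1$. Let $x_0,x_0'$ be such points, with values $t\le t'$. The set $\partial\Omega\cap\{f>t\}$ consists of two arcs. On each of them $\max f>1$, so each contains one of the two arcs of $\partial\Omega\cap\{f>t'\}$. By Remark 3 these arcs are joined by a path in $\{f>t'\}\cup\{x_0'\}$, and are separated by a path in $\{f<t\}\cup\{x_0\}$. The two paths must meet, so $x_0=x_0'$. Thus the degree of $Df$ on $B$ is at least $-1$, a contradiction. \qed

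\begin{lemma}
If $p\ge3$, no solution is collapsed. If $2\le p<3$ and $u$ is collapsed, then $\omega/\ell\to0$ as $h\to\infty$.
\end{lemma}

\emph{Proof.} We adapt the entropy monotonicity for curve flows (see \cite{An1}), keeping track of the error. Unmarked integrals are taken in $\theta$. By \eqref{supp}, $\cA'=\int vr=I+E'$, where
$$I=\int\frac{v(1+v^2)}{F(v)},\qquad E(h)=\int_1^h\!\!\int\frac{vq}{F(v)} .$$
Since $1/F\le r$, we have $I'=(p-1)\int(-v_h)/F\le(p-1)\int(-v_h)r$. Also $\cA''=\int(rv_h+v^2-v_\theta^2)$. Hence $J=\alpha I+(1-\alpha)\cA'$ satisfies
$$J'\le(1-\alpha)\Big(\frac{\cA'^2}{2\cA}-\cD\Big),\qquad\cD=\frac{(\int vr)^2}{2\cA}+\int(v_\theta^2-v^2).$$
Minkowski's inequality for mixed areas says that $\cD\ge0$. Put $\Theta=J\cA^{-\frac{1-\alpha}2}$. As $(1-\alpha)\cA'\le J=\cA'-\alpha E'$, we obtain
\begin{equation}\label{mono}
(\log\Theta)'\le\frac\alpha2\frac{E'}{\cA}-(1-\alpha)\frac{\cD}{\cA'} .
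\end{equation}
As in the proof of \eqref{rho},
\begin{equation}\label{Jlow}
J\ge I\ge\int v^{1-p}\ge ch^{p-1}\rho^{2-p}/d .
\end{equation}

To estimate $E$, let $g\ge0$ be bounded and Lipschitz. Then
$$\frac d{dh}\int g(v)r=\int\big(g(v)v-g'(v)q\big).$$
Since $\int v$ is the derivative of the perimeter, $\int_1^h\int g'(v)q\le\pi d\sup g$. Let $v_0=h^{-\frac1{p-1}}$. Take $g=0$ on $[0,v_0]$ and $g'=v/F(v)$ beyond $v_0$. Where $v\le v_0$, use $vq/F\le v_0r$. This gives
\begin{equation}\label{E}
E\le Cd\,h^{\frac{p-2}{p-1}}\quad(p>2),\qquad E\le Cd\log(2h)\quad(p=2).
\end{equation}
For $p>2$, \eqref{rho} and \eqref{E} yield
$$\int_{h/2}^h\frac{E'}{\cA}\le\frac{4E(h)}{\cA(h)}\le C\Big(\frac dh\Big)^{\frac2{p-1}},$$
and $d/h\to0$ by Lemma 2. Below, $\beta$ denotes small positive constants. We conclude, for $p>2$, that
\begin{equation}\label{err}
\int_1^h\frac{E'}{\cA}=o(\log h),\qquad\text{and}\qquad\int_h^\infty\frac{E'}{\cA}\le Ch^{-\beta}\ \text{ if } d\le\ell^{1+o(1)} .
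\end{equation}

\emph{The case $p>3$.} By \eqref{mono} and \eqref{err}, $\Theta\le h^{o(1)}$. Since $(\cA^{\frac{1+\alpha}2})'\le C\Theta$, we get $\cA\le\ell^{2+o(1)}$. On the other hand \eqref{rho} gives $\cA\ge c\ell^2(d/\ell)^{\frac{p-3}{p-1}}$. Hence $d\le\ell^{1+o(1)}$. Repeating the argument with the second part of \eqref{err}, we get $\Theta\le C$, $\cA\le C\ell^2$ and $d\le C\ell$. Finally $\rho\ge c\ell$ by \eqref{rho}.

\emph{The case $p=3$.} Here area does not control eccentricity, and we use the affine isoperimetric inequality, as is done for ancient flows in \cite{Iv}. Suppose $u$ is collapsed. By Lemma 4, $s$ is $\pi$-periodic. By \eqref{rho}, $\cA\ge ch^{3/2}$ and $h/\rho^2\to0$. Applied to the John ellipse, \eqref{ell} gives $1\le Ch/\rho^2+Ch^3/\cA^2$. Together with \eqref{Jlow} and $\cA'\le2\cA/h$, this shows that
$$\cA\approx h^{3/2}\approx\ell^2,\qquad\cA'\approx h^{1/2},\qquad\Theta\approx1 .$$

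At a given height, apply a linear map of determinant one that makes $s\approx\ell$. We transform $v$ like $s$, as a homogeneous function of degree one. This preserves $\cA$, $\int vr$, $\int v^{-2}$, $\cD$, the range of $v/s$, and the inequality $r\ge v^{-3}$. Choose $\kappa$ such that $f=v-\kappa s$ has mean zero. Replacing $v$ by $f$ does not change $\cD$. Since $f$ is $\pi$-periodic, $\cD\ge\int(f_\theta^2-f^2)\ge c\sup f^2$. With $\delta=h\cD/\cA'$ we obtain
\begin{equation}\label{osc}
\Big|\frac vs-\kappa\Big|\le\frac{C\sqrt\delta}h,\qquad\text{and hence}\qquad\Big|\frac d{dh}\log\frac{\max s}{\min s}\Big|\le\frac{C\sqrt\delta}h
\end{equation}
in the original coordinates. By \eqref{mono} and \eqref{err}, $\int_1^h\delta\,dh/h=o(\log h)$. So $\log(d/\rho)=o(\log h)$, and $d\le\ell^{1+o(1)}$. The second part of \eqref{err} now shows that $\Theta$ has a limit $\Theta_\infty>0$ and that $\int^\infty(\delta+hE'/\cA)\,dh/h<\infty$.

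Choose heights tending to infinity along which $\delta+hE'/\cA\to0$. After the linear maps above, a subsequence satisfies $s/\ell\to s_\infty$ and $\ell^{1/3}v\to\kappa_\infty s_\infty$ uniformly, with $\kappa_\infty>0$. We have $r\ge v^{-3}$ and $\int v(r-v^{-3})=2\pi+E'=o(\cA')$. Therefore $s_\infty''+s_\infty=(\kappa_\infty s_\infty)^{-3}$, and the limit curve is an ellipse. Since $J=\int v^{-2}+2\pi+\frac23E'$, it follows that $\Theta_\infty=2\pi^{2/3}$.

At every height, the affine isoperimetric inequality gives
$$\int v^{-2}\le\int r^{2/3}\le2\pi^{2/3}\cA^{1/3}.$$
So $\Theta\le\Theta_\infty+C(1+E')h^{-1/2}$. By \eqref{err}, each interval $[h,2h]$ contains a height where $\Theta\le\Theta_\infty+Ch^{-\beta}$. Integrating \eqref{mono} from that height to infinity gives $\int_{2h}^\infty\delta\,dh/h\le Ch^{-\beta}$. Summing over dyadic intervals, we find $\int^\infty\sqrt\delta\,dh/h<\infty$. By \eqref{osc}, $d/\rho$ is bounded. As $\cA\approx\ell^2$, the solution is not collapsed after all.

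\emph{The case $2\le p<3$.} Suppose that $u$ is collapsed, but that $\omega\ge c_0\ell$ at heights $h_j'\to\infty$. By Lemma 3 and \eqref{Jlow}, $\Theta(h_j')\ge c_1>0$. Fix a small $\eps<c_0$, and let $h_j$ be the last height below $h_j'$ at which $\omega=\eps\ell$. Then $h_j\to\infty$. On $[h_j/2,h_j']$ we have $\omega\ge\eps\ell/2$, so $s\approx\ell$ there, with constants depending on $\eps$. By \eqref{E}, the integral of $E'/\cA$ over this interval tends to zero. Choose $k_j\in[h_j/2,h_j]$ with $hE'/\cA\to0$ at $k_j$. By \eqref{mono}, $\Theta(k_j)\ge c_1-o(1)$.

At $k_j$ we have $v\to0$ and $\omega/d\le C\eps$, the latter because $d\ge c\ell$ by \eqref{rho}. By central symmetry, $s\ge c(\omega+d|\sin(\theta-\theta_0)|)$ for some $\theta_0$. So H\"older's inequality gives
$$I\le2\int r^{1-\alpha}\le2(2\cA)^{1-\alpha}\Big(\int s^{1-p}\Big)^\alpha\le C\cA^{1-\alpha}\Big(\frac{\omega^{2-p}}d\log\frac d\omega\Big)^\alpha .$$
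Hence $\Theta(k_j)\le C(\omega/d)^{\frac{3\alpha-1}2}\log^\alpha(d/\omega)+o(1)$, with $C$ independent of $\eps$. For small $\eps$ this is a contradiction. \qed

\medskip
We turn to solutions that are not collapsed, for any $p>0$. For large $h$ they satisfy $s\approx\ell$, by Lemma 3 or by \eqref{round}. Concavity of $s$ in $h$ then gives $v\approx\ell^{-\alpha}$. Set
$$\tau=\log\ell,\quad\sigma=e^{-2\alpha\tau},\quad S=s/\ell,\quad V=S+S_\tau=\ell^\alpha v,\quad R=S_{\theta\theta}+S .$$
By \eqref{supp}, the quantity $\ell F(v)(Lu-1)$ equals
\begin{equation}\label{Q}
\cQ(S):=\frac{1+\sigma(V^2+V_\theta^2)}R-\sigma(V_\tau-\alpha V)-V^p(1+\sigma V^2)^{\frac{3-p}2}.
\end{equation}

\begin{lemma}
If $u$ is not collapsed, then $|V_\theta|+\sqrt\sigma|V_\tau|\le C$ and $R=V^{-p}+O(\sqrt\sigma)$ for large $\tau$.
\end{lemma}

\emph{Proof.} We use a gradient estimate of the type in \cite{Yau}. Let $\psi=\log\nu$ and $Q=|\nabla\psi|^2$, so that $\cL\psi=-Q-|A|^2$. We work on a band $\Sigma\cap\{|z-h|<\eta h\}$, with $\eta\le\frac12$ fixed and $h$ large. There $\nu\approx\ell^{-\alpha}$ and $|A|\le H\approx\ell^{-1}$. The last identity in \eqref{nu} and the Codazzi equations control every component of $\nabla A$ but one, and $\nabla H$ controls that one. So $|\nabla A|\le C(|\nabla^2\psi|+Q+H^2)$. Also $\nabla b=(p-1)\nabla\psi\otimes b+pHA$. Given $\eps>0$, Bochner's formula therefore yields
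\begin{equation}\label{boch}
\tfrac12\cL Q\ge(1-\eps)|\nabla^2\psi|^2-\nabla\psi\cdot\nabla Q-(p-1)Q\,b\cdot\nabla\psi-\eps Q^2
\end{equation}
wherever $\ell^2Q$ is sufficiently large.

Let $\chi$ be a cutoff function of $z/h$ for the band. Then $|\nabla\chi|^2+|\cL\chi|\le C\ell^{-2}$. Consider a maximum point of $\Phi=\log(\chi^2Q)+\varphi(\psi)$, where $\varphi$ is chosen below with $|\varphi'|\le1$. Suppose $\chi^2\ell^2Q$ is very large there. Then $\nabla\log Q=-\varphi'\nabla\psi+O(\eps\sqrt Q)$ and $|\cL\log\chi|+|A|^2\le\eps Q$.

If $p\ge1$, take $\varphi=\psi$. Convexity gives $b\cdot\nabla\psi\le0$. Since $|\nabla^2\psi|^2\ge|\nabla Q|^2/(4Q)$, inequality \eqref{boch} gives $\cL\log Q\ge(\frac32-C\eps)Q$. So $\cL\Phi\ge(\frac12-C\eps)Q>0$, which is impossible.

If $p<1$, use $|b\cdot\nabla\psi|\le2|\nabla^2\psi|+2Q$ in \eqref{boch} to get $\cL Q\ge-C_0Q^2$, with $C_0$ absolute. Take $\varphi=\frac12(C_0+3)(\psi+\alpha\log\ell)^2$. By \eqref{round} and convexity, $|\varphi'|\le1$ on the band if $\eta$ is small. Then $\cL\Phi\ge(1-C\eps)Q>0$, which is again impossible.

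We have shown that $|\nabla\nu|\le C\nu/\ell$. The normal curvature of $\Sigma$ in the horizontal direction is $r^{-1}(1+v^2)^{-1/2}$, and by \eqref{nu} it equals $H+O(|\nabla\nu|)$. So $r\approx\ell$. The coordinate vectors $\partial_\theta$ and $\partial_h$ on $\Sigma$ have lengths $r$ and $(1+v^2+v_\theta^2)^{1/2}$. Hence $|v_\theta|\le Cv$ and $|v_h|\le Cv/\ell$. This is the first assertion, and the second follows from $\cQ(S)=0$. \qed

\begin{lemma}
If $u$ is not collapsed, there are a shrinker $S_*$ and $\eps>0$ such that
\begin{equation}\label{adm}
|S-S_*|+|V-S_*|+|R-S_*^{-p}|\le Ce^{-\eps\tau},\qquad|V_\theta|+\sqrt\sigma|V_\tau|\le C .
\end{equation}
\end{lemma}

\emph{Proof.} We use the reduction method of Simon \cite{Si}. Norms are those of $L^2(d\theta)$ unless marked. The functional
$$\cF(S)=\int\Big(\frac{S_\theta^2-S^2}2+\int_1^St^{-p}dt\Big)d\theta$$
has gradient $\cG(S)=S^{-p}-R$. By Lemma 6, the functions $S(\cdot,\tau)$, $\tau\ge0$, form a precompact set in $C^2$, and $\cG(S)=S^{-p}-V^{-p}+O(\sqrt\sigma)$. Since $S_\tau=V-S$,
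\begin{equation}\label{grad}
\frac d{d\tau}\cF(S)\ge c(\|\cG(S)\|^2+\|S_\tau\|^2)-C\sigma .
\end{equation}
So $S$ converges in $C^2$ to a shrinker $S_*$ along some sequence of times, and $\cF(S)\to\cF(S_*)$ as $\tau\to\infty$.

\emph{Claim.} Every $f$ near $S_*$ in $H^2$ satisfies $\cF(S_*)-\cF(f)\le C\|\cG(f)\|^2$.

Let $\Pi$ be the orthogonal projection onto $N=\ker\cG'(S_*)=\ker\cJ$. For small $y\in N$, the implicit function theorem gives a unique $\Psi(y)$ near $S_*$ with $\Pi(\Psi(y)-S_*)=y$ and $\cG(\Psi(y))\in N$. For $y=\Pi(f-S_*)$ we have $\|f-\Psi(y)\|_{H^2}\le C\|\cG(f)\|$, and hence $|\cF(f)-\cF(\Psi(y))|\le C\|\cG(f)\|^2$. It remains to show that $\cF(\Psi(y))\ge\cF(S_*)$.

If $S_*$ lies in a manifold of shrinkers of dimension $\dim N$, then $\Psi$ parametrizes that manifold and $\cF\circ\Psi$ is constant. By the list in Section 1, the only other case is $S_*=1$ and $1+p=k^2$ with an integer $k\ge3$. After a rotation $y=t\cos k\theta$, and
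$$\cF(1+w)-\cF(1)=\int\Big(\frac{w_\theta^2-k^2w^2}2+\frac{pk^2}6w^3-\frac{pk^2(p+2)}{24}w^4+O(|w|^5)\Big).$$
It follows that $\Psi(y)=1+t\cos k\theta+t^2(\frac p4-\frac p{12}\cos2k\theta)+O(|t|^3)$, and that
$$\cF(\Psi(y))-\cF(1)=\frac{\pi pk^2(p-3)}{48}\,t^4+O(|t|^5)\ge0 .$$
This proves the Claim.

Let $\mathcal E=\cF(S_*)-\cF(S)+C'\sigma$ with $C'$ large. By \eqref{grad}, $\mathcal E$ decreases to zero. By the Claim, $-\mathcal E'\ge c\mathcal E$ and $-(\sqrt{\mathcal E})'\ge c\|S_\tau\|$ as long as $S$ is near $S_*$. By precompactness, closeness to $S_*$ in $L^2$ implies closeness in $C^2$. So $S$ stays near $S_*$ from some time on, and converges exponentially in $L^2$. Interpolation gives exponential convergence in $C^0$. Difference quotients of the concave function $s(\theta,\cdot)$ give the same for $V$, and Lemma 6 gives it for $R$. \qed

\medskip
\emph{Proof of the second part of Theorem 1.} If $u$ is not collapsed, apply Lemma 7. If it is collapsed, then $2\le p<3$ and $\omega/\ell\to0$, by \eqref{round} and Lemma 5. By Lemmas 3 and 4, every subsequential limit of $\Omega_h/\ell$ is one of two perpendicular axes of symmetry. By continuity in $h$ it is always the same axis. Convexity and symmetry now give $u_h\to0$ on that axis and $u_h\to\infty$ off it. \qed

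\section{\textbf{Proof of Theorem 2}}
Fix a shrinker $S_*$ and let $N=3(1+\alpha)$. We call a smooth function $S$, defined for large $\tau$, \emph{admissible} if it satisfies \eqref{adm} for some $\eps>0$ and $\cQ(S)=O(e^{-N\tau})$. Translations of $\R^3$ preserve \eqref{adm}. So every entire solution with $u_h\to u_\Gamma$ gives an admissible $S$. We write $f=O_2(\mu)$ if the $L^2(d\theta\,d\tau)$ norm of $f$ over $T\le\tau\le T+1$ is $O(e^{-\mu T})$.

\begin{lemma}
Let $w$ be the difference of two admissible functions. Then one of the following holds.

\emph{(a)} $w=e^{-\lambda\tau}\varphi+O_2(\mu)$, where $\varphi\ne0$, $\cJ\varphi=\lambda\varphi$ and $0<\lambda<\mu$. Moreover $e^{\lambda\tau}w\to\varphi$ in $C^1$ along a sequence of times $\tau\to\infty$.

\emph{(b)} $|w|\le Ce^{-\mu\tau}$ for some $\mu>1+\alpha$.
\end{lemma}

\emph{Proof.} Put $[w]=|w|+|w_\theta|+|w_{\theta\theta}|+|w_\tau|+\sqrt\sigma|w_{\theta\tau}|+\sigma|w_{\tau\tau}|$, which is bounded. Let $a=\alpha S_*^{p+1}$ and $b=\alpha S_*^{1-p}$. Subtracting the two expressions \eqref{Q} gives, for some small $\eps>0$,
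$$Pw:=w_\tau+\cJ w+\sigma bw_{\tau\tau}=O(e^{-\eps\tau}[w]+e^{-N\tau}).$$
For compactly supported $f$, integration by parts gives
\begin{gather*}
\iint af_\tau f_{\theta\theta}=-\iint a'f_\tau f_\theta,\qquad\iint\sigma bf_\tau f_{\tau\tau}=\alpha\iint\sigma bf_\tau^2,\\
\iint\sigma abf_{\theta\theta}f_{\tau\tau}=\iint\sigma\big(abf_{\theta\tau}^2+(ab)'f_\tau f_{\theta\tau}+2\alpha abf_\tau f_{\theta\theta}\big).
\end{gather*}
Expand $\|f_\tau+af_{\theta\theta}+\sigma bf_{\tau\tau}\|^2$ and use $\|f_\theta\|^2\le\|f\|\|f_{\theta\theta}\|$. We get $\|[f]\|\le C(\|Pf\|+\|f\|)$ if $f$ is supported where $\tau$ is large. Applying this to $w$ times a cutoff in $\tau$ gives
$$\|[w]\|_{[T,T+1]}\le C\|w\|_{[T-1,T+2]}+Ce^{-\eps T}\|[w]\|_{[T-1,T+2]}+Ce^{-NT}.$$
After finitely many iterations we find, for $0<\mu\le N$, that
\begin{equation}\label{reg}
w=O_2(\mu)\quad\text{implies}\quad[w]=O_2(\mu).
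\end{equation}

Suppose $w=O_2(\mu)$ with $0<\mu\le1+\alpha$, as is true for $\mu=\eps$. The function $\tilde w=w+\sigma bw_\tau$ satisfies
$$\tilde w_\tau+\cJ\tilde w=g:=Pw+(\cJ-2\alpha)(\sigma bw_\tau).$$
Expand in orthonormal eigenfunctions $\varphi_j$ of $\cJ$, so that $\tilde w_j'+\lambda_j\tilde w_j=g_j$. Choose $\mu'\in(\mu+\frac\eps2,\mu+\eps)$ that is not an eigenvalue. By \eqref{reg},
$$\sum_j|\lambda_j-\mu'|^{-2}\|e^{\mu'\tau}g_j\|_{L^2(\tau_0,\infty)}^2<\infty .$$
Integrate the $j$th equation from $\infty$ if $\lambda_j<\mu'$, and from $\tau_0$ otherwise. This gives $\tilde w_j=c_je^{-\lambda_j\tau}+\hat w_j$ with $\|e^{\mu'\tau}\hat w_j\|\le|\lambda_j-\mu'|^{-1}\|e^{\mu'\tau}g_j\|$. The decay of $\tilde w$ forces $c_j=0$ when $\lambda_j<\mu$. Hence
$$w=\sum_{\mu\le\lambda_j<\mu'}c_je^{-\lambda_j\tau}\varphi_j+O_2(\mu').$$
If the sum is nonzero, we have the expansion in (a). By \eqref{reg}, along some sequence of times $e^{\lambda\tau}w$ then tends to $\varphi$ in $L^2$ and is bounded in $H^2$, so it converges in $C^1$. If the sum is zero, we repeat the argument with $\mu'$ in place of $\mu$. Unless (a) occurs, we reach $\mu>1+\alpha$ in finitely many steps. Then (b) follows from \eqref{reg}, since the $L^2$ norms of $w$, $w_\tau$ and $w_{\theta\theta}$ control $\sup|w|$. \qed

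\medskip
In case (b), the two functions on the plane whose level curves are described by the admissible functions differ by $o(1)$ at infinity, because $s_h\approx\ell/h$. If both are entire solutions, they coincide by the maximum principle.

\begin{lemma}
Let $u\ne\tilde u$ be normalized solutions with blow-downs $u_\Gamma$ and $u_{\tilde\Gamma}$. Let $k\ge2$ be the vanishing order of $u-\tilde u$ at the origin. Then $k\le\max\{2,n_\alpha\}$. If $\Gamma=\tilde\Gamma$, then $2k+1\le\dim E_\Gamma$.
\end{lemma}

\emph{Proof.} By Remark 3, each curve $\partial\Omega_h$ contains $2k$ arcs lying alternately inside and outside $\tilde\Omega_h$. At the normal of any point of an inner arc we have $s<\tilde s$. On a maximal outer arc, take a point farthest from $\tilde\Omega_h$. At its normal, $s-\tilde s$ equals that distance. Hence $w=S-\tilde S$ has at least $2k$ zeros at every time.

Suppose $\Gamma=\tilde\Gamma$. Then case (a) of Lemma 8 holds. The zeros of $\varphi$ are simple, so there are at least $2k$ of them. Number the eigenfunctions $\varphi_0,\varphi_1,\dots$ by decreasing eigenvalue. By Sturm's theorem \cite[Chapter 8]{CL}, $\varphi_{2j-1}$ and $\varphi_{2j}$ have exactly $2j$ zeros. So $2k+1\le\dim E_\Gamma\le2n_\alpha+1$.

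Suppose $\Gamma\ne\tilde\Gamma$, so that $p\ge3$. The curves $\gamma=(S_*,S_*')$ and $\tilde\gamma=(\tilde S_*,\tilde S_*')$ lie on level sets of the strictly convex function $\frac12(x^2+y^2)+\frac{x^{1-p}}{p-1}$, whose minimum is at $(1,0)$. Say the level of $\gamma$ is at least that of $\tilde\gamma$. Then $\gamma$ winds $n$ times around $(1,0)$, where $2\le n\le\max\{2,n_\alpha\}$. The curve $\gamma-(1-t)\tilde\gamma-t(1,0)$ never vanishes, by uniqueness for the ODE if $t=0$ and by convexity if $0<t\le1$. So $\gamma-\tilde\gamma$ winds $n$ times around the origin, and it always crosses the vertical axis clockwise. Thus $S_*-\tilde S_*$ has exactly $2n$ zeros, all simple. Since $w\to S_*-\tilde S_*$ in $C^1$, we get $k\le n$. \qed

\medskip
To construct solutions we use the Dirichlet problem for \eqref{MA} on a disc $B_R$. Any smooth extension of the boundary data becomes a subsolution after adding a large multiple of $|\xi|^2-R^2$. By Jiang, Trudinger and Yang \cite{JTY}, for smooth boundary data there is therefore a unique solution $\phi\in C^\infty(B_R)\cap C^2(\overline B_R)$ of \eqref{MA}. Its transform
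$$\phi^*(x)=\max_{|\xi|\le R}(x\cdot\xi-\phi(\xi))$$
is a convex $C^1$ function on $\R^2$, and it solves \eqref{eq} wherever $|D\phi^*|<R$.

\medskip
\emph{Proof of the first part of Theorem 2.} Here $n_\alpha\le2$, so by Lemmas 4 and 9 a normalized solution is determined by $D^2u(0)$. This matrix is positive and has trace one. In view of Theorem 1, it remains to construct $u^\mu$.

For $t\ge0$, let $\phi_t$ solve \eqref{MA} in $B_R$ with boundary values $t\xi_1^2$. Put $u=\phi_t^*+\phi_t(0)$. This function is even in each variable and vanishes at the origin. By \eqref{DW} it solves \eqref{eq} in $B_{\log R}$, with interior estimates independent of $t$. By the comparison principle it depends continuously on $t$, and so does $D^2u(0)$. For $t=0$ it is radial, and $u_{11}(0)=\frac12$.

We have $\phi_t\ge t\xi_1^2-C_R$ by comparison, and $\phi_t(0)\le0$ by convexity. So $u(x_1,0)\le\frac{x_1^2}{4t}+C_R$. By convexity, $u(x_1,0)\le(1+C_R)/\sqrt t$ for $|x_1|\le1\le t$. Hence $u_{11}(0)\to0$ as $t\to\infty$. Choose $t$ with $u_{11}(0)=\mu$, and let $R\to\infty$ along a subsequence. The limit is an entire solution which is not a cylinder, and it is the required $u^\mu$. \qed

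\medskip
\emph{Proof of the second part of Theorem 2.} Let $\Lambda$ be the additive semigroup generated by $2\alpha$ and the positive eigenvalues of $\cJ$. For $y\in E_\Gamma$, let $y_\mu$ be its component in $\ker(\cJ-\mu)$. We look for
\begin{equation}\label{formal}
\bar S_y=S_*+\sum_{\mu\in\Lambda,\ \mu\le N}e^{-\mu\tau}P_\mu(\theta,\tau)
\end{equation}
with $\cQ(\bar S_y)=O(e^{-N\tau})$, where each $P_\mu$ is a polynomial in $\tau$ with smooth coefficients. Taylor expansion of \eqref{Q} leads to equations $(\partial_\tau+\cJ-\mu)P_\mu=f_\mu$. Here $f_\mu$ is a polynomial determined by the $P_{\mu'}$ with $\mu'<\mu$. There is exactly one polynomial solution for which $P_\mu(\cdot,0)$ has component $y_\mu$ in $\ker(\cJ-\mu)$. This defines $\bar S_y$, which is admissible. If $\lambda$ is the least eigenvalue with $y_\lambda\ne y_\lambda'$, then for some $\eps>0$
\begin{equation}\label{layer}
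\bar S_y-\bar S_{y'}=e^{-\lambda\tau}(y_\lambda-y'_\lambda)+O(e^{-(\lambda+\eps)\tau}).
\end{equation}
Let $\bar u_y$ be the function, defined outside a compact set, whose level curve at height $h$ has support function $\ell\bar S_y$.

Let $u$ be an entire solution with $u_h\to u_\Gamma$. Start with $y=0$ and apply Lemma 8 to $S-\bar S_y$. In case (a), replace $y$ by $y+\varphi$ and repeat. By \eqref{layer} the eigenvalue increases at each step, so we arrive at case (b). Thus $u-\bar u_y\to0$ for some $y$. This $y$ is unique, by \eqref{layer} and because all eigenvalues are at most $1+\alpha$. Also $y$ determines $u$, by the maximum principle.

It remains to show that every $y$ occurs. For $\bar u=\bar u_y$ we have $-hv_h/v\to\frac\alpha{1+\alpha}$, so $D^2\bar u>0$ at large heights. Also $L\bar u=1+O(\bar u^{-3})$. Fix a large $h_0$ and a small $\delta$. Take a regularized maximum of $\bar u$ and $h_0+1+\delta|x|^2$ between the levels $h_0$ and $h_0+2$, and use the quadratic function inside. This extends $\bar u$ to $\R^2$ with $D^2\bar u>0$. Choose $M$ with $(1+M)^{-1}<L\bar u<1+M$.

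Fix a smooth positive function $\chi$ with $\chi=M$ for $t\le1$, $\chi=Ct^{-2}$ for large $t$, and $0\le-t\chi'\le\min\{2\chi,\alpha/4\}$. For large $h_1$ define $g_\pm$ by
$$g_\pm'(h)=(1+\chi(h/h_1))^{\mp1},\qquad\lim_{h\to\infty}(g_\pm(h)-h)=0,$$
and put $u_\pm=g_\pm(\bar u)$. Then $u_-\le\bar u\le u_+$. Since $h|g_\pm''|/g_\pm'\le\frac\alpha4<\frac\alpha{1+\alpha}$, we have $D^2u_\pm>0$.

We claim that $Lu_+<1<Lu_-$. As $p\ge3$, both coefficients in the middle of \eqref{supp} are nondecreasing in $W$. So the claim holds on $\{\bar u\le h_1\}$ by the choice of $M$. At heights $h\ge h_1$ we have $|g_\pm''|\le2|g_\pm'-1|/h$ and $|g_\pm'-1|\ge c(h_1/h)^2$. Also $W^{p-1}/h\le C\ell^{-2\alpha}$. Hence
$$\pm(1-Lu_\pm)\ge|g_\pm'-1|(1-C\ell^{-2\alpha})-Ch^{-3},$$
with constants independent of $h_1$. The right side is positive if $h_1$ is large.

Let $\phi_R$ solve \eqref{MA} in $B_R$ with boundary values $\bar u^*$. On $\partial B_R$ we have $u_+^*\le\phi_R\le u_-^*$. At an interior maximum of $\phi_R-u_-^*$ we would have
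$$1=\mathrm{tr}\big(a(D^2\phi_R)^{-1}\big)\ge\mathrm{tr}\big(a(D^2u_-^*)^{-1}\big)=Lu_->1 .$$
In the same way $\phi_R-u_+^*$ has no interior minimum. So $u_+^*\le\phi_R\le u_-^*$ in $B_R$. It follows that $\phi_R^*\le u_+$ everywhere, and that $\phi_R^*\ge u_-$ where $|Du_-|\le R$. As $R\to\infty$, a subsequence of the convex functions $\phi_R^*$ converges to an entire solution $u$ with $u_-\le u\le u_+$. Thus $u-\bar u_y\to0$. \qed

\medskip
\emph{Proof of the third part of Theorem 2.} There are no entire cylinders, so we may assume that $u$ is normalized. By \eqref{round}, both $u$ and the bowl blow down to the circle, for which $\dim E_\Gamma=3$. By Lemma 9 they coincide. \qed

\section{\textbf{Proof of Corollary 1}}
Two normalized solutions with the same Taylor polynomial of degree $m$ coincide, by Lemma 4 if one of them is collapsed and by Lemma 9 otherwise.

For $\frac18\le\alpha\le\frac12$ we have $m=2$, and the family $u^\mu$ shows that degree one is not enough. For $\alpha<\frac18$ we have $m=n_\alpha\ge3$. Let $\Gamma$ be an $m$-fold shrinker, and let $u$ be the solution belonging to $y=0$. The function $\bar S_0$ is invariant under rotation by $2\pi/m$, and by uniqueness so is $u$. Thus $u$ is normalized after subtracting a constant. Its difference from the bowl begins with a harmonic polynomial that is invariant under this rotation, and so has degree at least $m$. Hence these two distinct solutions have the same Taylor polynomial of degree $m-1$.

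For $\alpha\in[\frac18,\frac13)\cup(\frac12,\infty)$ the circle is the only shrinker, and \eqref{round} follows from Theorem 1. For $\alpha<\frac18$ and for $\alpha=\frac13$, Theorem 2(ii) provides solutions with other blow-downs. For $\frac13<\alpha\le\frac12$ the circle has $\dim E_\Gamma=3$. By Lemma 9, a normalized solution satisfying \eqref{round} then equals all its rotations. So \eqref{round} fails for every $u^\mu$ with $\mu<\frac12$. \qed

\begin{thebibliography}{99}
\bibitem{An1} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998), 315--371.
\bibitem{An2} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003), 443--459.
\bibitem{BC} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, \emph{Ancient solutions for flow by powers of the curvature in $\R^2$}, arXiv:2005.07642.
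\bibitem{Chen} S. Chen, \emph{Convex solutions to the power-of-mean curvature flow}, Pacific J. Math. 276 (2015), 117--141; arXiv:1210.7363.
\bibitem{CCK1} B. Choi, K. Choi and S. Kim, \emph{Translating surfaces under flows by sub-affine-critical powers of Gauss curvature}, arXiv:2104.13186.
\bibitem{CCK2} B. Choi, K. Choi and S. Kim, \emph{Continuous family of surfaces translating by powers of Gauss curvature}, arXiv:2402.17075.
\bibitem{CS1} K. Choi and L. Sun, \emph{Ancient finite entropy flows by powers of curvature in $\R^2$}, arXiv:2011.02639.
\bibitem{CS2} K. Choi and L. Sun, \emph{Classification of ancient flows by sub-affine-critical powers of curvature in $\R^2$}, arXiv:2012.01727.
\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.
\bibitem{HN} P. Hartman and L. Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. 81 (1959), 901--920.
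\bibitem{HIMW} D. Hoffman, T. Ilmanen, F. Mart\'in and B. White, \emph{Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1805.10860.
\bibitem{Iv} M. N. Ivaki, \emph{Classification of compact convex ancient solutions of the planar affine normal flow}, J. Geom. Anal. 26 (2016), 663--671.
\bibitem{JTY} F. Jiang, N. S. Trudinger and X.-P. Yang, \emph{On the Dirichlet problem for Monge--Amp\`ere type equations}, Calc. Var. Partial Differential Equations 49 (2014), 1223--1236; arXiv:1303.0595.
\bibitem{Os} R. Osserman, \emph{Proof of a conjecture of Nirenberg}, Comm. Pure Appl. Math. 12 (1959), 229--232.
\bibitem{Re} S. Rengaswami, \emph{Classification of bowl-type translators to fully nonlinear curvature flows}, J. Geom. Anal. 34 (2024).
\bibitem{RW} R. T. Rockafellar and R. J.-B. Wets, \emph{Variational Analysis}, Springer, 1998.
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.
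\bibitem{SX} J. Spruck and L. Xiao, \emph{Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature}, Amer. J. Math. 142 (2020), 993--1015.
\bibitem{TS} J. Torres Santaella, \emph{Rotationally symmetric translating solitons of fully nonlinear extrinsic geometric flows: classification and applications}, arXiv:2512.23623.
\bibitem{Wang} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011), 1185--1239.
\bibitem{Yau} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975), 201--228.
\end{thebibliography}

\end{document}
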